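\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{hyp}{Hyp$(n,r)$}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbf C}
\newcommand{\bR}{\mathbf R}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bk}{\mathbf k}
\newcommand{\bK}{\mathbf K}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\ratmap}{\dashrightarrow}
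\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Hilb}{Hilb}

\begin{document}

\title[Free abelian groups of large dynamical rank]{Free abelian groups of large dynamical rank and quotients of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G\simeq\bZ^r$ act on a normal complex projective variety $X$ of dimension $n$, every non-trivial element having positive entropy. By a theorem of Dinh and Sibony, $d=n-1-r$ is non-negative. We prove that if $r\ge 2n/3$, then $X$ fibers equivariantly over a family of finite quotients of abelian varieties of dimension at least $n-3d$. In particular, every primitive action in this range comes from an abelian variety. Nothing is assumed about the singularities, the canonical class or the periodic subvarieties of $X$.
\end{abstract}

\maketitle

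\section{Introduction}

\noindent
Let $X$ be a normal complex projective variety, and let $N^1(X)$ be its real N\'eron--Severi space. An automorphism of $X$ has \emph{positive entropy} if its spectral radius on $N^1(X)$ exceeds $1$. The \emph{dynamical rank} of an abelian group of automorphisms is its rank modulo the elements of null entropy. Dinh and Sibony \cite{DS04} bounded this rank by $\dim X-1$, which raises the problem of describing the varieties on which it is large. We use the notation of Hu and Li \cite{HL21}.

\begin{hyp}
The variety $X$ is normal and projective of dimension $n$, the group $G\simeq\bZ^r$ is a subgroup of $\Aut(X)$ with $r\ge1$, and every non-trivial element of $G$ has positive entropy.
\end{hyp}

We call $d\coloneqq n-1-r$ the \emph{corank}. The basic examples are groups of units acting on an abelian variety $A$ and on its quotients $A/F$ by finite groups. Surfaces provide many other examples, of rank one \cite{Can99}. In higher dimensions, the principal known result is due to De-Qi Zhang.

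\begin{theorem}[{cf.~\cite{Zha16}}]
Let $(X,G)$ satisfy {\rm Hyp}$(n,n-1)$ with $n\ge3$. If $X$ is not rationally connected, then it is birational to a finite quotient of an abelian variety, equivariantly for a finite-index subgroup of $G$.
\end{theorem}

Hu and Li \cite{HL21} obtained a partial classification in corank one. It assumes a minimal model in Kodaira dimension zero and uniruledness in negative Kodaira dimension, and it leaves Calabi--Yau and rationally connected varieties undescribed. Li \cite{Li26} has since studied the rank $n-\kappa(X)-1$ when $\kappa(X)>0$. These arguments pass to a variety of maximal rank, where a sum of nef eigenclasses is big. In positive corank there may be directions in which $G$ has no exponential growth, and then no such big class exists.

Our main result treats every corank $d$, as soon as $n\ge 3d+3$.

\begin{theorem}\label{thmA}
Let $(X,G)$ satisfy {\rm Hyp}$(n,r)$ with $r\ge 2n/3$, and put $d=n-1-r$. After replacing $G$ by a finite-index subgroup, there are $G$-equivariant dominant maps of projective varieties
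\[
X\ratmap Y\longrightarrow B,
\]
with connected general fibers, such that the following assertions hold.
\begin{itemize}
\item[(1)] $G$ acts trivially on $B$, and has dynamical rank at least $r-2d$ on $Y$.
\item[(2)] A very general fiber of $Y\to B$ is $G$-equivariantly birational to the quotient $A/F$ of an abelian variety by a finite group. The elements of $G$ act on $A/F$ through affine automorphisms of $A$.
\item[(3)] $\dim A\ge n-3d\ge3$.
\end{itemize}
\end{theorem}

Call $G$ \emph{primitive} if no finite-index subgroup preserves a rational fibration whose base has dimension strictly between $0$ and $n$. The following is an immediate consequence.

\begin{corollary}
Let $(X,G)$ satisfy {\rm Hyp}$(n,r)$. Suppose that $G$ is primitive and $r\ge 2n/3$, or that $r=n-1\ge2$. Then $X$ is birational to a finite quotient of an abelian variety, equivariantly for a finite-index subgroup of $G$.
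\end{corollary}

\begin{remark}
(1) Rationally connected varieties are included. Neither the minimal model program nor abundance is used.

(2) The base $B$ is needed. Units act on a non-isotrivial family of abelian varieties with real multiplication over a complete curve, and this action has corank one.

(3) We do not claim that the constants are optimal. The product of $d$ surfaces with a variety of maximal rank has corank $d$, so the best one could hope for is $r>n/2$ and $\dim A\ge n-2d$. We do not prove this. The hypothesis $r\ge2n/3$ enters only through Lemma~\ref{lem:rank}.
\end{remark}

Here is an outline of the proof. From the rank we extract nef eigenclasses $c_1,\dots,c_g$, no two of whose exponents add up to zero. The main new point, Lemma~\ref{lem:lower}, is that a polarization can then be shrunk in the directions of the $c_i$ while it stays large in all the others. This gives almost invariant polarizations of bounded volume, compared with which every equivariant bundle is negligible. A Wronskian on a $\bP^1$-bundle over a self-product then produces an invariant frame of the tangent bundle on a finite cover. Finally, non-abelian Hodge theory \cite{Moc11,CDY22} shows that this cover is irregular.

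The comparison of jets at a general point with jets over the diagonal comes from the recent work on non-vanishing and abundance initiated by OpenAI; see \cite{JE26,LA26} for its Wronskian form. We adapt it to equivariant torsors under both $\mathbb G_m$ and $\mathbb G_a$. We also use the differentiation method of \cite{EKL95,HK03} and Mumford's derivation of vanishing theorems from Bogomolov's inequality \cite{Rei77}.

\section{Preliminaries}

\noindent
We refer to \cite{Laz04} for volumes and Seshadri constants. We write $D\preceq D'$ if $D'-D$ is pseudo-effective; classes on different birational models are compared on a common one. Two products of divisor classes are equivalent, written $\equiv$, if they have the same intersection numbers with all products of divisors. The letter $H$ denotes a very ample class, and pullbacks are often omitted.

If $M,M'$ are nef on an $m$-dimensional variety, Siu's inequality reads
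\begin{equation}\label{eq:siu}
(M^m)\,M'\preceq m\,(M'\cdot M^{m-1})\,M.
\end{equation}
By a \emph{Fujita approximation} of a big class $L$ we mean an ample $\bQ$-class $M$ on a higher smooth model such that $L-M$ is big, $M^m\ge\vol(L)/2$ and $L\cdot M^{m-1}\le2\vol(L)$. It exists by Fujita's theorem and \cite[Theorem~4.1]{BDPP13}. If $M'\preceq L$ is nef, then $M'\cdot M^{m-1}\le (M+M')^m\le2^{m}\vol(L)$, and hence
\begin{equation}\label{eq:fujita}
M'\preceq m2^{m+1}M.
\end{equation}

\subsection{Semilinear actions}

The generic fiber of an equivariant fibration carries only a semilinear action (cf.~\cite{AX26}), so we allow such actions from the start. Fix a free group $\Gamma$ of finite rank and a surjection $\Gamma\to G$, with kernel $\Gamma_0$. We pass to finite-index subgroups without changing notation. The words \emph{invariant} and \emph{equivariant} refer to some finite-index subgroup.

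A \emph{$\Gamma$-field} is a field $\bk$, abstractly isomorphic to $\bC$, with an action of $\Gamma$. A \emph{$\Gamma$-variety} is a projective $\bk$-variety with a compatible action by scheme automorphisms, such that $\Gamma_0$ fixes an ample class. It is \emph{complex} if the action on $\bk$ is trivial. For a normal variety it is enough that $\Gamma_0$ fix a big class, because the stabilizer of a big class acts on $N^1$ through a finite group. After passing to a finite-index subgroup, the action on $N^1$ factors through $G$.

Products, invariant subvarieties, invariant subvarieties of Hilbert schemes, and functorial resolutions of $\Gamma$-varieties are again $\Gamma$-varieties. A \emph{cover} is an equivariant generically finite surjection from a smooth $\Gamma$-variety. A \emph{fibration} is an equivariant dominant rational map with connected general fibers. Using the Hilbert scheme, we can model any fibration by a morphism of smooth $\Gamma$-varieties.

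Since $\Gamma$ is free, its action on a field lifts to the algebraic closure. Thus Galois closures of covers are covers, and geometric generic fibers of fibrations are $\Gamma$-varieties. More generally, the generic member of an invariant family is an invariant object over a larger $\Gamma$-field. An \emph{extension} always means an extension of $\Gamma$-fields.

\subsection{Non-resonant systems}

Let $X$ be a smooth $\Gamma$-variety and put $\mathfrak a=G\otimes\bR$. Taking logarithms of moduli of eigenvalues decomposes $N^1(X)$ into generalized weight spaces, with \emph{weights} in $\mathfrak a^*$. An \emph{eigenclass} is a non-zero common eigenvector.

Let $\Xi\not\equiv0$ be a product of nef eigenclasses, possibly empty. Put $V_\Xi=N^1(X)/\{v:\Xi v\equiv0\}$, and let $\mathcal C_\Xi\subset V_\Xi$ be the closure of the image of the nef cone. This cone contains no line. The next lemma is essentially contained in \cite{DS04}.

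\begin{lemma}\label{lem:DS}
Every vertex of the convex hull of the weights of $V_\Xi$ is the weight of an eigenvector in $\mathcal C_\Xi$. If $u_1,\dots,u_s\in\mathcal C_\Xi$ are eigenvectors with distinct weights, then $\Xi u_1\cdots u_s\not\equiv0$.
\end{lemma}

\begin{proof}
Choose an element of $G$ on which the given vertex is larger than every other weight. By the Perron--Frobenius theorem, its leading eigenspace meets $\mathcal C_\Xi$ in a non-zero invariant cone. This cone contains a common eigenvector because $G$ is abelian.

For the second assertion put $\Psi=\Xi u_1\cdots u_{s-2}$. By induction, $\Psi u_{s-1}$ and $\Psi u_s$ are non-zero. If $\Psi u_{s-1}u_s\equiv0$, they are proportional by the Hodge index theorem. This is impossible, since their weights differ.
\end{proof}

Fix $a\in\mathfrak a$. The \emph{exponent} of a weight $w$ is $w(a)$. A class is \emph{neutral} if it lies in the sum of the weight spaces of exponent zero. For $t\in\bZ$ choose $\gamma_t\in\Gamma$, with $\gamma_{-t}=\gamma_t^{-1}$, whose image lies within bounded distance of $ta$. A class $D$ is neutral exactly when $\|\gamma_t^*D\|\le e^{o(|t|)}$. It follows that
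\begin{equation}\label{eq:nobig}
\text{if some neutral class is big, then every nef eigenclass has exponent zero.}
\end{equation}

\begin{definition}
A \emph{non-resonant system}, or simply a \emph{system}, of length $g\ge0$ on $X$ consists of nef eigenclasses $c_1,\dots,c_g$, with exponents $a_1,\dots,a_g$, such that:
\begin{itemize}
\item[(N1)] $a_i+a_j\ne0$ for all $i,j$, including $i=j$;
\item[(N2)] $c_i^2\equiv0$ for all $i$, and $\Theta\coloneqq c_1\cdots c_g\not\equiv0$;
\item[(N3)] all exponents of $V_\Theta$ are zero.
\end{itemize}
The system is \emph{strict} if the $a_i$ are distinct. We write $x=c_1+\dots+c_g$ and $k=\dim X-g$.
\end{definition}

Condition (N3) is empty when $k=0$. Otherwise it is equivalent to
\begin{equation}\label{eq:growth}
\Theta\cdot\gamma_t^*D\cdot H^{k-1}\le e^{o(|t|)}\quad\text{for one, or for every, big class }D.
\end{equation}
Applying $\gamma_t$ to $\Theta\cdot H^k$ shows that $\sum a_i=0$. So a system of positive length has $g\ge3$.

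\begin{lemma}\label{lem:rank}
Let $(X,G)$ satisfy {\rm Hyp}$(n,r)$, with $X$ smooth and $r\ge2n/3$. For a suitable $a$, there is a strict system on $X$ of length $g\ge n-3d$, whose weights span a space of dimension at least $r-2d$.
\end{lemma}

\begin{proof}
The weights of $N^1(X)$ span $\mathfrak a^*$. Otherwise infinitely many elements of $G$ would have bounded eigenvalues, and the quotient of two of them would have null entropy. Since determinants are $\pm1$, the convex hull of the weights has dimension $r$. Lemma~\ref{lem:DS} gives nef eigenclasses $e_0,\dots,e_r$, with distinct weights $w_0,\dots,w_r$ spanning $\mathfrak a^*$, such that $\Xi=e_0\cdots e_r\not\equiv0$. By the same lemma, the convex hull of the weights of $V_\Xi$ has at most $d$ vertices. Hence the common kernel $\mathfrak b$ of these weights has dimension at least $r-d$.

Let $g$ be the number of $w_i$ that are non-zero on $\mathfrak b$. Whenever $w_i=\pm w_j\ne0$ on $\mathfrak b$ for some $i\ne j$, replace $\mathfrak b$ by $\mathfrak b\cap\ker w_i$. This does not decrease $2\dim\mathfrak b-g$. When the process stops,
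\begin{equation}\label{eq:count}
2\dim\mathfrak b-g\ge2(r-d)-(r+1)=r-2d-1=3r-2n+1>0.
\end{equation}
Take $a\in\mathfrak b$ general, and let the $c_i$ be those $e_j$ whose exponent is non-zero. Their exponents have distinct absolute values.

If (N3) failed, there would be an eigenvector $u\in\mathcal C_\Theta$ of non-zero exponent. Lemma~\ref{lem:DS}, applied to $u$ and the remaining $e_j$, would give $\Xi u\not\equiv0$, contrary to the choice of $\mathfrak b$. If $c_i^2\not\equiv0$, the same lemma in $V_{c_i}$ would give $c_i\Theta\not\equiv0$, contrary to (N3). So we have a strict system.

Its weights span $\mathfrak b^*$ and have sum zero there, so $\dim\mathfrak b\le g-1$. Together with \eqref{eq:count}, this gives $\dim\mathfrak b\ge r-2d$ and $g\ge r-2d+1=n-3d$.
\end{proof}

\begin{lemma}\label{lem:inherit}
Let $X$ be a smooth $\Gamma$-variety with a system $(c_i)$.
\begin{itemize}
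\item[(1)] The two pullbacks of the $c_i$ together form a system on $X\times X$.
\item[(2)] Let $Y\to X$ be an equivariant surjection, with $Y$ smooth. If some invariant class on $Y$ is big on the generic fiber, then the $c_i$ pull back to a system on $Y$.
\item[(3)] Suppose that the system is strict, and let $\pi\colon X\ratmap B$ be a fibration with geometric generic fiber $F$. On suitable smooth models, the $c_i$ with $c_i|_F\not\equiv0$ form a system on $F$, and the others are pulled back from a system on $B$.
\end{itemize}
\end{lemma}

\begin{proof}
For (1) and (2), use \eqref{eq:growth} with $D=H_1+H_2$ and $D=\xi+mH$ respectively, where $\xi$ is the invariant class and $m\gg0$.

For (3), choose $B$ so that the graph $\mathcal X\subset X\times B$ is flat over it, and put $f=\dim F$. Let $c$ be nef with $c|_F\equiv0$, and set $c'=\pi_*(c\cdot H^f)/(H^f\cdot F)$. Let $C$ be a general complete intersection curve on a resolution of $\mathcal X$. On the integral variety $\mathcal X\times_BC$, the Hodge index theorem shows that $c$ is numerically a multiple of a fiber. Hence $c\cdot C=\pi^*c'\cdot C$. Such curves span the space of curve classes, so $c\equiv\pi^*c'$.

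Thus $\Theta=\Theta_F\cdot\pi^*\Theta_B$, and (N2) holds on $F$ and $B$ by Lemma~\ref{lem:DS}. For products $\alpha,\beta$ of ample classes on $B$ and $X$, of the appropriate degrees, we have
\[
(\Theta_B\cdot\alpha)(\Theta_F\cdot\beta\cdot F)=\Theta\cdot\pi^*\alpha\cdot\beta.
\]
Applying $\gamma_t^*$ to one factor of $\alpha$ or $\beta$ gives \eqref{eq:growth} on $B$ and on $F$.
\end{proof}

\subsection{Simple varieties}

\begin{definition}
A $\Gamma$-variety $X$ is \emph{simple} if, for every extension $\bK$, every invariant subvariety of $X_\bK$ that dominates the scheme $X$ is a point or is $X_\bK$.
\end{definition}

In other words, there is no invariant covering family of subvarieties of intermediate dimension. Simplicity is preserved by extensions and covers. An equivariant rational map from a simple variety is constant or generically finite. Apply this to the linear systems of invariant divisors and use \eqref{eq:nobig}. If $X$ is smooth and simple, with a system of positive length, we obtain
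\begin{equation}\label{eq:const}
\cO(U)=\bk\quad\text{for every invariant dense open subset }U\subset X.
\end{equation}

\begin{lemma}\label{lem:simple}
Let $X\to B$ be a fibration of smooth complex $\Gamma$-varieties. Suppose that $X$ has a strict system, of positive length on the geometric generic fiber $F$. Suppose also that for no cover $X'$ of $X$ is there an equivariant factorization $X'\ratmap Y\ratmap B$ by dominant maps with $\dim B<\dim Y<\dim X$. Then $F$ is simple.
\end{lemma}

\begin{proof}
Otherwise there is an invariant subvariety $S\subset\Hilb(X)$ whose universal family $\cW$ dominates $X$, and whose generic member $W$ lies in a fiber, with $0<\dim W<\dim F$.

Suppose that $c_i|_W\equiv0$ but $c_i|_F\not\equiv0$. Let $X\ratmap R$ be the nef reduction of $c_i$ \cite{Leh15}: its general fibers are $c_i$-trivial, and it contracts all $c_i$-trivial curves through a very general point. Then $X\ratmap B\times R$ contracts $W$ but not $F$, which is excluded. So the same classes $c_i$ are trivial on $W$ and on $F$.

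A general member of $S$ through a general point is determined by its jet of some fixed order at that point (cf.~\cite{PZ03}). Thus $\cW$ is birational to an invariant subvariety of the Grassmann bundle of a jet bundle of $X$. By Lemma~\ref{lem:inherit}(2), applied with the Pl\"ucker class, the system pulls back to $\cW$. By part (3), each component of the geometric generic fiber of $S\ratmap B$ has a system of length zero. All its classes are therefore neutral.

Let $X'$ be the Stein factorization of $\cW\to X$, and let $S_p\subset S$ be the fiber over $p\in X'$. The map $p\mapsto[S_p]\in\Hilb(S)$ determines the image of $p$ in $B$. It is not constant along $F$, because $W\ne F$. By hypothesis it is generically finite. Hence, for large $j$, a general $j$-tuple of points of $S_p$ determines $p$ up to finitely many choices. So the main component of the $j$-th fiber power of $\cW$ over $X'$ is generically finite onto its image in $S^j$. Over the geometric generic point of $B$, it has a big neutral class and dominates $F$. This contradicts \eqref{eq:nobig}.
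\end{proof}

\subsection{Seshadri constants}

Let $\varepsilon(M)$ denote the Seshadri constant of an ample class $M$ at a very general point. The following is an equivariant form of the method of \cite{EKL95,HK03}.

\begin{lemma}\label{lem:sesh}
Let $L$ be a big class on a smooth $\Gamma$-variety $Z$ of dimension $m$. Suppose that $\gamma^*L\preceq\lambda L$ for all $\gamma$ in a symmetric generating set of $\Gamma$. Let $M$ be a Fujita approximation of $L$. Then $Z$ has a fibration, possibly onto a point, whose geometric generic fiber $W$ has dimension $e\ge1$ and satisfies
\[
M^e\cdot W\le\bigl(C\varepsilon(M)\bigr)^e.
\]
Here $C$ depends only on $m$ and $\lambda$.
\end{lemma}

\begin{proof}
Work on the model carrying $M$. A \emph{$t$-family} is an irreducible family of pointed integral curves $(\ell,z)$, whose marked points dominate $Z$, such that $M\cdot\ell<t\mult_z\ell$. Let $K_t\subset\bk(Z)$ be the field of functions that are constant on the general member of every $t$-family. These fields are algebraically closed in $\bk(Z)$. They decrease with $t$, and are proper for $t>\varepsilon(M)$.

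Put $\lambda'=m2^{m+1}\lambda$. By \eqref{eq:fujita}, $\gamma^*M\preceq\lambda'M$ for each generator, so $\gamma^*K_{\lambda't}\subset K_t$. For some $t=2\varepsilon(M)\lambda'^j$ with $j\le m$, we have $K_t=K_{\lambda't}$. This field is invariant, and defines the fibration. We show that $M^e\cdot W\le(et)^e$.

Regard $W$ as a variety over $K_t$, and take $l$ large and divisible. View the elements of $K_t(W)\otimes H^0(W,lM)$ as rational sections on $W\times W$. For a subvariety $V\subset W\times W$ containing the diagonal $\Delta$, let $\mu(V)$ be the largest multiplicity along $V$ of a non-zero such section. Counting dimensions gives $\mu(\Delta)\ge l(M^e\cdot W)^{1/e}-o(l)$, whereas $\mu(W\times W)=0$.

Fix a $t$-family, and consider the pairs consisting of $(z,z')\in V$ and a member $(\ell,z')$. Take a component dominating both $V$ and the family. Let $V'\supset V$ be swept out by its curves $\{z\}\times\ell$. Choose a section $s$ realizing $\mu(V)$, and let $\mu'$ be its multiplicity along $V'$. Since $V'$ dominates the second factor, some derivative of $s$ of order $\mu'$ in the first variable does not vanish on $V'$. This derivative has multiplicity at least $\mu(V)-\mu'$ along $V$. Restricting it to $\{z\}\times\ell$ gives $\mu(V)-\mu'<lt$. Hence $\mu(V')>\mu(V)-lt$.

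Starting from $\Delta$, after at most $e$ strict enlargements we reach a $V$ that cannot be enlarged. Its fiber $V^{z'}=\{z:(z,z')\in V\}$ is then constant as $z'$ moves along a general member of any $t$-family. By the definition of $K_t$, it is independent of the general point $z'\in W$. It contains $z'$, so $V=W\times W$. Therefore $\mu(\Delta)\le elt$.
\end{proof}

\subsection{Parallelizable varieties}

We use two results of non-abelian Hodge theory on a smooth complex quasi-projective variety $U$.

The first is due to Mochizuki \cite[Theorem~1.2.1 and Chapter~16]{Moc11}. An irreducible algebraic flat connection on $U$ underlies a wild harmonic bundle. On a suitable compactification, and after local ramified covers, the eigenforms of its Higgs field are the forms $d\phi$ up to logarithmic terms, where $2\phi$ runs through the irregular values of the connection.

The second is due to Cadorel, Deng and Yamanoi \cite[Corollary~B]{CDY22}. If $\pi_1(U)$ has a Zariski dense representation in a semisimple group of positive dimension, then a proper birational modification of a finite \'etale cover of $U$ has a dominant morphism to a variety of log general type of positive dimension.

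\begin{lemma}\label{lem:parallel}
Let $U$ be a dense open subset of a smooth complex projective variety $X$ of positive dimension. If $\cO(U)=\bC$ and $T_U$ is trivial, then $q(X)=h^1(X,\cO_X)>0$.
\end{lemma}

\begin{proof}
Suppose that $q(X)=0$. Since $U$ has only constant units, $H^1(U,\bC)=0$. A closed regular $1$-form on $U$ is thus the differential of a regular function, and so is zero.

The Lie algebra $\mathfrak g=H^0(U,T_U)$ has dimension $\dim U$. The tautological $\mathfrak g$-valued $1$-form satisfies the Maurer--Cartan equation. A linear form on $\mathfrak g/[\mathfrak g,\mathfrak g]$ gives a closed $1$-form, so $\mathfrak g$ is perfect. Let $\mathfrak s$ be a simple quotient, with adjoint group $\mathsf S$. We obtain a flat connection on $V\otimes\cO_U$ for every representation $V$ of $\mathsf S$.

Let $\cF\subset V\otimes\cO_U$ be an algebraic flat subbundle. Then $c_1(\cF)=0$ in $H^2(U,\bC)$, so $\det\cF$ is torsion because $q(X)=0$. Since $\cO(U)=\bC$, the map from $U$ to the Grassmannian of $V$ is constant. Thus $\cF$ comes from a subrepresentation. In particular, $\mathfrak s\otimes\cO_U$ is irreducible.

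Let $\theta$ be the Higgs field given by Mochizuki's theorem. The coefficients of its characteristic polynomial are algebraic symmetric differentials on $U$, hence constant in our frame. So its eigenforms belong to $\mathfrak g^*$. They are closed. Indeed, let $\Pi$ be the projector onto a generalized eigenbundle and $\nabla$ the Chern connection. Then $\nabla\theta=0$ and $\nabla\Pi$ is off-diagonal, whence $d\operatorname{tr}(\theta\Pi)=0$. Therefore all eigenforms vanish, and the connection has regular singularities.

Every monodromy-invariant subspace of every $V$ now gives an algebraic flat subbundle, and is thus $\mathsf S$-invariant. By Chevalley's theorem, the monodromy is Zariski dense in $\mathsf S$. The second result above gives a finite \'etale cover $\widehat U$ with two sections of a tensor power of $\Omega^1_{\widehat U}$ whose ratio is a non-constant function. This is impossible, since that bundle is trivial and $\cO(\widehat U)=\bC$.
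\end{proof}

\section{Proof of Theorem \ref{thmA}}

\noindent
We first construct the polarizations, then treat simple varieties, and finally assemble the theorem.

\subsection{Shrinking a polarization}

On an $e$-dimensional variety, put $\widehat h^j(D)=\limsup_l h^j(lD)/l^e$. These functions extend continuously to real classes \cite{Kur06}. For nef $L_1,L_2$, the Morse inequalities \cite{Ang96} give
\begin{equation}\label{eq:morse}
e!\,\widehat h^j(L_1-L_2)\le\binom ej L_1^{e-j}L_2^j,\qquad
e!\,(\widehat h^0-\widehat h^1)(L_1-L_2)\ge L_1^e-eL_1^{e-1}L_2.
\end{equation}
We write $\nu$ for the numerical dimension of a nef class. The first lemma involves no group action.

\begin{lemma}\label{lem:vanish}
Let $Y$ be smooth and projective of dimension $m$. Let $x$ be nef with $\nu(x)=g\ge3$, and let $D\in N^1(Y)$. There are only finitely many prime divisors $E_i$ with $\nu(x|_{E_i})\le g-3$. Moreover, there are an effective combination $E$ of them and $t_0>0$ with the following property. Let $x_\delta=x+\delta H+o(\delta)$ be rational, and let $Y_p$ be a general complete intersection of $p\le g-3$ members of a very ample multiple of $x_\delta$. Then, for all small $\delta>0$,
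\[
\widehat h^1(Y_p,D+E-t_0x_\delta)=0.
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Put $k=m-g$. We find a proper closed subset $\cN\subset Y$ and $C>0$ such that
\begin{equation}\label{eq:uniform}
W\cdot H^{k+1}\le C\,W\cdot H^k\cdot x
\end{equation}
for every $(k+1)$-dimensional subvariety $W\not\subset\cN$.

Let $\mathcal Z\subset Y\times|H|^k$ be the universal intersection of $k$ hyperplane sections. For large $C$, the class $Cx-H$ is big on its generic fiber over $|H|^k$. So, up to a pullback from $|H|^k$, it is the class of an effective $\bR$-divisor on $\mathcal Z$. Let $\cN$ consist of the points of $Y$ whose whole fiber lies in this divisor. If $W\not\subset\cN$, the general curve section of $W$ is not contained in the divisor, which proves \eqref{eq:uniform}.

Let $E_i\not\subset\cN$ be a prime divisor. Apply \eqref{eq:uniform} to its general sections by $x_\delta$ and $H$, and let $\delta\to0$. This gives $\nu(x|_{E_i})\ge g-1$, and proves the finiteness assertion.

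\emph{Step 2.} Let $E_i$ run through the divisorial components of $\cN$, and put $\nu_i=\nu(x|_{E_i})$. For $j\le g-3$, set $q_j(u,v)=u\cdot v\cdot x^jH^{m-j-2}$. We choose $E$ so that
\begin{equation}\label{eq:correct}
q_{\nu_i}(D+E,E_i)<0\quad\text{whenever }\nu_i\le g-3.
\end{equation}
We have $q_j(x,x)>0$. If $\nu_i=j$, then $q_j(x,E_i)=0$ and $q_j(H,E_i)>0$. The matrix of $q_j$ on these divisors has non-negative entries off the diagonal, so it is negative definite by the Hodge index theorem. Hence some effective combination of them is negative on each. The divisors with $\nu_i<j$ lie in the kernel of $q_j$. We obtain \eqref{eq:correct} by adding such combinations for $j=g-3,\dots,0$ in turn.

\emph{Step 3.} Put $L=t_0x_\delta-D-E$. On $Y_p$, write $\langle u,v\rangle=u\cdot v\cdot H^{m-p-2}$. We claim that for $t_0$ large and all small $\delta$, we have $\langle L,L\rangle>0$ and $\langle L,P\rangle\ge\eta\langle H,P\rangle$ for every prime divisor $P\subset Y_p$, with $\eta>0$ independent of $P$.

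The first inequality holds because $x^{p+2}\not\equiv0$. If $P\not\subset\cN$, the second follows from \eqref{eq:uniform}. Otherwise $P=E_i\cap Y_p$ by Bertini's theorem. If $\nu_i>p$, then $E_i\cdot x^{p+1}H^{m-p-2}>0$, and it suffices to take $t_0$ large. If $\nu_i\le p$, then
\[
E_i\cdot x_\delta^p\equiv\binom p{\nu_i}\delta^{p-\nu_i}\bigl(E_i\cdot x^{\nu_i}H^{p-\nu_i}+o(1)\bigr),
\]
and we use \eqref{eq:correct}.

\emph{Step 4.} These conditions on $L$ are open. It is therefore enough to prove $H^1(Y_p,-L)=0$ for an integral divisor $L$ satisfying them. This is Mumford's argument. Any extension of $\cO(L)$ by $\cO$ is $H$-unstable by Bogomolov's inequality. Its saturated destabilizing subsheaf is $\cO(L-P)$, where $P\ge0$ and
\[
\langle L-2P,H\rangle>0,\qquad\langle L-P,P\rangle\le0.
\]
Thus $\langle P,P\rangle\ge\langle L,P\rangle\ge0$. It follows that $L-2P$ has positive square and positive degree, while $\langle L-2P,P\rangle\le0$. The Hodge index theorem forces $P=0$, so the extension splits.
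\end{proof}

\begin{lemma}\label{lem:lower}
Let $Y$ be a smooth $\Gamma$-variety with a system of length $g>0$. There are a neutral class $\zeta$ and $c>0$ such that $D\preceq\|D\|\zeta$ for every neutral class $D$, and
\[
\vol(\zeta+sx)\ge cs^g\qquad(0<s\le1).
\]
\end{lemma}

\begin{proof}
Put $m=\dim Y$. Let $D$ be the neutral component of an ample class $H'$. Take $E$ and $t_0$ from Lemma~\ref{lem:vanish}, and set $D'=D+E$. The finitely many divisors in that lemma are permuted by $\Gamma$, so $E$ and $D'$ are neutral. We shall prove that $\vol(D'+sx)\ge cs^g$.

This suffices. Indeed, $D'$ and $E$ are then pseudo-effective, and $D$ ranges over an open set of neutral classes. So the pseudo-effective neutral classes form a cone with non-empty interior in the neutral space. Take for $\zeta$ a large multiple of an interior point.

Write $x_\delta=\sum c_{i,\delta}$, with $c_{i,\delta}=c_i+\delta H/g+o(\delta)$ rational. Choose $N$ such that all $Nc_{i,\delta}$ are very ample. Let $Y=Y_0\supset\dots\supset Y_g$ be cut out by very general members of $|Nx_\delta|$. Put
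\[
h_p^j(u)=N^{-p}\,\widehat h^j(Y_p,D'+ux_\delta),\qquad\chi_p=h^0_p-h^1_p.
\]
Summing the restriction sequences from $Y_p$ to $Y_{p+1}$ gives, for $u\le v$,
\begin{equation}\label{eq:restrict}
\begin{gathered}
h^1_p(v)\le h^1_p(u)+\int_u^vh^1_{p+1},\qquad
h^1_p(u)\le h^1_p(v)+\int_u^vh^0_{p+1},\\
\chi_p(v)\ge\chi_p(u)+\int_u^v\chi_{p+1}.
\end{gathered}
\end{equation}
Below, $o(1)$ refers to $\delta\to0$.

\emph{Step 1: $h_p^j(0)=o(1)$ for $p=g-2,g-1$ and all $j$.} Degenerate each hypersurface to a union of general members of the $|Nc_{i,\delta}|$. Let $L$ be any class such that $L\pm D'$ are nef. Semicontinuity, \eqref{eq:morse} and $c_i^2\equiv0$ give
\[
\limsup_{\delta\to0}h^j_p(0)\le C\sum_{|I|=p}\ \inf_L\Bigl(L^{m-p}\cdot\prod_{i\in I}c_i\Bigr).
\]
As $D'$ is neutral, we may take $L=e^{o(|t|)}\gamma_t^*H$. The term indexed by $I$ is then at most $\exp(-t\sum_Ia_i+o(|t|))$. Now $\sum_Ia_i$ is minus the sum of the one or two remaining exponents, so it is non-zero by (N1). Choosing the sign of $t$ separately for each $I$, we see that every infimum is zero.

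\emph{Step 2: $\chi_g(u)\ge c'>0$ for $u\in[0,1]$ and small $\delta$.} Let $v$ be a weight component of $H'$ with exponent $b\ne0$. The classes $e^{-tb+o(|t|)}\gamma_t^*H\pm v$ are nef. By (N3), their first term tends to zero in $V_\Theta$ as $tb\to+\infty$. So there is a nef class $L_2$, arbitrarily small in $V_\Theta$, such that $D+L_2$ is ample. Note that $D=H'$ in $V_\Theta$, that $x_\delta^g\to g!\,\Theta$, and that $x_\delta^{g+1}\to0$. The second inequality of \eqref{eq:morse}, with $L_1=D+L_2+ux_\delta$, proves the assertion with $D$ in place of $D'$.

By the restriction sequences to the components of $E\cap Y_g$ and by \eqref{eq:morse}, adding $E$ decreases $\chi_g$ by at most $C\,E\cdot x_\delta^gH^{k-1}=o(1)$. When $k=0$, we simply have $\chi_g=x_\delta^g$.

\emph{Step 3.} For $u\le0$ we have $h^0_{g-1}(u)\le h^0_{g-1}(0)=o(1)$. The second inequality of \eqref{eq:restrict} and Step~1 give $h^1_{g-2}=o(1)$ uniformly on $[-t_0,0]$. For $p\le g-3$, Lemma~\ref{lem:vanish} gives $h^1_p(-t_0)=0$. By the first inequality and descending induction, $h^1_p=o(1)$ on $[-t_0,0]$ for these $p$ as well.

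Thus $\chi_p(0)\ge-o(1)$ for all $p<g$. Iterating the third inequality and using Step~2, we get $\chi_0(s)\ge c's^g/g!-o(1)$. Now let $\delta\to0$.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $Y$ be a smooth $\Gamma$-variety of dimension $m=g+k$, with a system of length $g$. Let $M$ be a nef class on a birational model. If $M\preceq D+sx$, with $D$ neutral and $s>0$, then
\[
M^m\le(ms)^g\,M^k\cdot\Theta.
\]
\end{lemma}

\begin{proof}
Fix $i$, and put $\beta_t=(\gamma_t^*H)^k\prod_{j\ne i}c_j$. Since $\sum a_j=0$, the number $x\cdot\beta_t=c_i\cdot\beta_t$ stays between two positive constants. On the other hand, $|D\cdot\beta_t|\le e^{ta_i+o(|t|)}$. Hence $M\cdot\beta_t\le(s+o(1))\,c_i\cdot\beta_t$ as $ta_i\to-\infty$.

Put $V=c_1\cdots c_{i-1}$. Apply \eqref{eq:siu} on complete intersections approximating $V$, and intersect with the remaining factors of $\beta_t$. We obtain
\[
(M^{m-i+1}\cdot V)(c_i\cdot\beta_t)\le m\,(M^{m-i}\cdot Vc_i)(M\cdot\beta_t).
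\]
So $M^{m-i+1}\cdot V\le ms\,M^{m-i}\cdot Vc_i$. Combine these inequalities for $i=1,\dots,g$.
\end{proof}

Suppose that $g>0$, and consider $L=T\zeta+sx$ with $0<s\le1\le T$. From now on, constants are independent of $s$ and $T$. The last two lemmas give
\begin{equation}\label{eq:vol}
C^{-1}T^ks^g\le\vol(L)\le CT^ks^g.
\end{equation}
Also $\gamma^*L\preceq CL$ for $\gamma$ in a fixed finite generating set, so Lemma~\ref{lem:sesh} applies uniformly.

Let $M$ be a Fujita approximation of $L$. If the system is pulled back by $\pi\colon Y\to X$, then
\begin{equation}\label{eq:vertical}
H_Y\preceq C\,(M/T+\pi^*H_X).
\end{equation}
Indeed, Lemma~\ref{lem:upper} gives $(M/T)^k\cdot\Theta\ge C^{-1}$. So the nef class $M/T+\pi^*H_X$ has volume bounded below. It is also $\preceq CH_Y$, and \eqref{eq:siu} yields \eqref{eq:vertical}.

\subsection{Invariant frames}

Let $Y$ be a smooth $\Gamma$-variety of dimension $m=g+k$, with a system of length $g>0$. Let $\cE$ be an equivariant coherent sheaf on $Y$. Suppose that, on an invariant dense open subset $U$, it is of one of two types:
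\begin{itemize}
\item[(i)] a line bundle;
\item[(ii)] an equivariant extension of $\cO_U$ by $\cO_U$.
\end{itemize}
Let $Z^\circ\to U\times U$ parametrize the isomorphisms $\cE_{y_2}\to\cE_{y_1}$; in case (ii) we take isomorphisms of extensions. Over the diagonal, $Z^\circ$ is $U\times\mathbb G_m$ or $U\times\mathbb G_a$.

Take the closure of $Z^\circ$ in the projective completion of the sheaf of homomorphisms, and resolve it. We get a smooth $\Gamma$-variety $Z\to Y\times Y$ which is a $\bP^1$-bundle over $U\times U$. Let $\Sigma$ be the closure of its section at infinity. By Lemma~\ref{lem:inherit}, $Z$ has a system of length $2g$.

For $T\ge1$ put $s=T^{-k/g}$, and define
\[
L=T\zeta_Y+sx\ \text{ on }Y,\qquad\cL=T\zeta_Z+s(x_1+x_2)\ \text{ on }Z.
\]
Here the subscripts $1,2$ denote pullbacks from the two factors. Let $M$ and $\cM$ be Fujita approximations of $L$ and $\cL$. By \eqref{eq:vol}, $M^m$ stays between two positive constants.

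\begin{lemma}\label{lem:wronski}
If $\varepsilon(M)\ge\varepsilon_0>0$ for all large $T$, then $\varepsilon(\cM)$ is bounded as $T\to\infty$.
\end{lemma}

\begin{proof}
Let $Z_\Delta\subset Z$ be the closure of the part of $Z^\circ$ over the diagonal.

\emph{Step 1: every effective $\bR$-divisor $\cD\preceq\cL$ has $\mult_{Z_\Delta}\cD\le C$.} Adding an effective divisor, we may assume that $\cD\equiv2\cL$. Write $\cD=\theta\Sigma+\cD_0$ with $\Sigma\not\subset\cD_0$. Intersecting with a general fiber gives $\theta\le CT$. Push $\cD_0|_\Sigma$ forward to $Y\times Y$ and restrict it to $Y\times\{y\}$, with $y$ very general. We get an effective divisor $D$ with $\mult_yD\ge\mult_{Z_\Delta}\cD$.

These operations induce an equivariant linear map $N^1(Z)\to N^1(Y)$. So the class of $D$ is $2sx$ plus a neutral class of norm at most $CT$. By Lemma~\ref{lem:lower}, $D\preceq CL$. Hence
\[
\varepsilon_0^{m-1}\mult_yD\le D\cdot M^{m-1}\le C\,L\cdot M^{m-1}\le C'.
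\]

\emph{Step 2: few conditions are imposed over the diagonal.} Choose a rational class $\cL'$ such that $\cL-\cL'$ is ample and $\cL'-\cM$ is big. Let $u$ be the generic point of $\mathbb G_m$ or $\mathbb G_a$. Over an extension, $U\times\{u\}$ has an invariant closure $\Delta_u\subset Z_\Delta$, birational to $Y$. Let $1\le\sigma\le T$ be an integer. We claim that, for large divisible $l$, vanishing to order $2l\sigma$ along $\Delta_u$ imposes at most $C\sigma^{m+1}l^{2m+1}$ conditions on $H^0(Z,l\cL')$. Here $C$ is also independent of $\sigma$.

Blow up $\Delta_u$ and resolve equivariantly, so that the exceptional divisor $F$ over its generic point is smooth. The generic fiber of $F\to Y$ is $\bP^m$, and the system of $Y$ pulls back to $F$. For $0\le w\le2\sigma$, the class $(\cL-wF)|_F$ is the sum of $2sx$ and a neutral class. It is also $\preceq C(TH_Y+\sigma H_F)$, because $\cL|_F$ comes from $\Delta_u$, where $H_Y$ is big. Since $\Theta\cdot H_Y^{k+1}\equiv0$, Lemma~\ref{lem:upper} gives
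\[
\vol\bigl((\cL-wF)|_F\bigr)\le Cs^g(TH_Y+\sigma H_F)^{k+m}\cdot\Theta\le C's^gT^k\sigma^m=C'\sigma^m.
\]
Summing $h^0(F,l\cL'-iF)$ over $0\le i<2l\sigma$ proves the claim.

\emph{Step 3.} Suppose that $\varepsilon(\cM)>\sigma$. For large divisible $l$, the sections of $l\cL'$ generate $l\sigma$-jets at a general point of $Z$. Choose a subspace mapping isomorphically onto these jets. Its dimension is
\[
R=\binom{l\sigma+2m+1}{2m+1}.
\]
The determinant of the jet evaluation map defines an effective Wronskian divisor
\[
\cD\equiv Rl\Bigl(\cL'+\frac{\sigma}{2m+2}K_Z\Bigr)\preceq CRl\,\cL;
\]
here we used that $K_Z$ is neutral and $\sigma\le T$.

If $\sigma$ exceeds a fixed constant, Step~2 gives a basis of our subspace at least half of whose members vanish to order $2l\sigma$ along $\Delta_u$. Their columns in the jet matrix vanish to order $l\sigma$. So $\mult_{\Delta_u}\cD\ge Rl\sigma/2$. Since $u$ is generic, this is also the multiplicity along $Z_\Delta$. Step~1 now bounds $\sigma$ independently of $T$.
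\end{proof}

\begin{lemma}\label{lem:frame}
Let $X$ be a smooth simple $\Gamma$-variety with a system of positive length. Over an extension, some cover of $X$ has an invariant rational frame of its tangent bundle.
\end{lemma}

\begin{proof}
\emph{Step 1: correspondences.} Suppose that, over an extension $\bK$, there is an invariant subvariety $\Lambda\subset(X\times X)_\bK$ which dominates the scheme $X\times X$ and is generically finite and surjective over both factors $X_\bK$. Let $S$ be the locus over $\bk$ of its Hilbert point $b$. By generic smoothness, $T_bS$ generates the normal bundle of $\Lambda$ generically. The two projections identify this normal bundle generically with $T_\Lambda$. So $\dim X$ independent generic vectors of $T_bS$ give an invariant frame of $T_\Lambda$, and we are done.

We may therefore assume that no such $\Lambda$ exists, for any cover of $X$ over any extension.

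\emph{Step 2: multisections.} Let $Y\to X$ be as in Lemma~\ref{lem:inherit}(2), with relatively big invariant class $\xi$. Assume that $Y$ is \emph{minimal}: for no extension $\bK$ does a proper invariant subvariety of $Y_\bK$ dominate $X_\bK$. Let $\cE$ be of type (i) or (ii) on $Y$. We claim that, over an extension, $\cE$ has an invariant rational multisection which is non-zero in case (i) and lifts $1$ in case (ii).

Take $T$ large, and apply Lemma~\ref{lem:sesh} to $L$. As $\varepsilon(M)^m\le M^m$, the resulting fiber $W$ has bounded $M$-degree. By \eqref{eq:vertical}, it is not contracted to a point of $X$. By simplicity it dominates $X_\bK$, and by minimality it is all of $Y$. Lemma~\ref{lem:sesh} then says that $\varepsilon(M)\ge\varepsilon_0>0$.

By Lemmas~\ref{lem:wronski} and~\ref{lem:sesh}, $Z$ has a fibration whose geometric generic fiber $W\subset Z_\bK$ satisfies $\cM^e\cdot W\le C$, where $e=\dim W\ge1$. Apply \eqref{eq:vertical} to $Z\to X\times X$. It shows that $W$ is not contracted to a point of $X\times X$, and that $\cM$ has degree at least $T/C$ on a general fiber of $Z\to Y\times Y$. Moreover, $M_1+M_2\preceq C\cM$ by \eqref{eq:fujita}. If $W$ were a union of such fibers, we would get
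\[
\cM^e\cdot W\ge C^{-1}\cM\cdot(M_1+M_2)^{e-1}\cdot W\ge C'^{-1}T\varepsilon_0^{e-1},
\]
which is false for large $T$. So $W$ is generically finite onto its image in $Y\times Y$.

Let $z$ be the generic point of $W$, with images $(y_1,y_2)$ in $Y\times Y$ and $(p_1,p_2)$ in $X\times X$. It is a generic point of $Z$ over $\bk$. By simplicity, each $p_i$ is either algebraic or generic over any invariant intermediate field. By symmetry, we may assume that $p_1$ is generic over $\bK$. Then it is generic over $\bK(p_2)$, since otherwise the locus of $(p_1,p_2)$ would be a correspondence as in Step~1.

It is even generic over $\bK(y_2)$. If not, consider the locus of $(p_1,y_2)$ over $\overline{\bK(p_2)}$. It is generically finite over a subvariety of the fiber $Y_{p_2}$. The class $\xi$ is big on that subvariety, because $y_2$ is generic in $Y$ over $\bk$. The locus also maps onto the first factor $X$, and this contradicts \eqref{eq:nobig}.

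By minimality, $y_1$ is generic in $Y$ over $\overline{\bK(y_2)}$. The isomorphism $z\colon\cE_{y_2}\to\cE_{y_1}$ is algebraic over $\bK(y_1,y_2)$. Apply it to a generic vector of $\cE_{y_2}$ in case (i), or to a generic lift of $1$ in case (ii). This gives the required multisection.

\emph{Step 3: frames.} We show, by induction on the rank, that every equivariant coherent sheaf $\cF$ on $X$ acquires an invariant rational frame after an extension and a cover.

Consider the invariant subvarieties of the projectivized space of lines in $\cF$, over all extensions $\bK$, that dominate $X_\bK$. Choose one of least dimension, and let $Y$ be its resolution. Then $Y$ is minimal. Apply Step~2 to the tautological line bundle $\cE$. The norm of the multisection is an invariant rational section of a power of $\cE$. Its divisor does not dominate $X$, by minimality. But $\cE^{-1}$ is big on the generic fiber, so $Y\to X$ is generically finite. The multisection thus defines a cover on which $\cF$ has a non-zero invariant rational section $e_1$.

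By induction, the quotient of $\cF$ by the line spanned by $e_1$ has an invariant frame on a further cover. The preimage of the line spanned by each member of this frame is of type (ii). Step~2, with $Y=X$, lifts these members after further covers. Taking $\cF=T_X$ proves the lemma.
\end{proof}

\subsection{Abelian quotients}

Recall that a normal projective variety $Q$ is \emph{Q-abelian} if it has a finite cover by an abelian variety which is \'etale in codimension one. There is then a unique minimal such cover, and it is Galois \cite[Lemma~2.12]{NZ10}.

\begin{lemma}\label{lem:kummer}
Let $X$ be a smooth simple $\Gamma$-variety with a system of positive length. Then $X$ has finitely many invariant prime divisors. If $U$ is their complement, then
\[
Q=\operatorname{Proj}\bigoplus_{l\ge0}H^0(U,lH)
\]
is a Q-abelian birational model of $X$, independent of $H$.
\end{lemma}

\begin{proof}
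By simplicity, the invariant divisors over any extension are defined over $\bk$. We may therefore extend the field. By Lemma~\ref{lem:frame}, \eqref{eq:const} and Lemma~\ref{lem:parallel}, some cover $X'$ has $q(X')>0$. We may take it Galois, with group $F$.

The Albanese map $X'\to A$ is generically finite by simplicity. It is surjective, since otherwise Ueno's theorem would give an equivariant quotient of general type, contrary to simplicity and \eqref{eq:nobig}. Effective divisors on $A$ are semiample, so \eqref{eq:const} shows that $A$ has no invariant divisor. Hence the Stein factorization of $X'\to A$ is \'etale over $A$, and $X'\to A$ is birational.

For the same reason, $A\to A/F$ is \'etale in codimension one and $A/F\ratmap X$ contracts no divisor. The invariant divisors of $X$ are exactly those contracted on $A/F$. So $U$ and $A/F$ are isomorphic in codimension one. The image of $H$ on $A/F$ is big, hence ample. Therefore $Q=A/F$.
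\end{proof}

\begin{lemma}\label{lem:irregular}
Let $X\to B$ be a fibration of smooth complex $\Gamma$-varieties, whose geometric generic fiber is simple and has a system of positive length. If $B$ has no non-constant invariant rational function, then some cover $X'$ of $X$ has $q(X')>q(B)$.
\end{lemma}

\begin{proof}
Put $K=\bC(B)$. The union of the invariant divisors of the geometric generic fiber is Galois stable. So the model $Q$ of Lemma~\ref{lem:kummer} is defined over $K$, and $\Gamma$ acts on it. Let $A\to Q_{\overline K}$ be the minimal abelian cover, and spread these varieties out.

A very general $b\in B$ has a Zariski dense orbit \cite{BGR17}, and $A_{\gamma b}\simeq A_b$ for all $\gamma$. Up to isomorphism, $A_b$ has finitely many polarizations of a given degree \cite{NN81}. So the moduli map is constant, and $A$ is defined over $\bC$. After conjugation by a translation, the Galois group of $A\to Q_{\overline K}$ has torsion translation parts. Hence $Q$ is a form of a complex Q-abelian variety $Q_0$, with minimal abelian cover $A_0$.

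Suppose first that $\Aut^\circ(Q_0)$ is trivial. Then all isomorphisms between $Q$ and $Q_0$ over $\overline K$ have the same field of definition. It is a $\Gamma$-stable finite extension $\bC(B')$ of $K$. The group $\Gamma$ acts diagonally on $Q_0\times B'$, and this action lifts to $A_0\times B'$. This gives the required cover.

Otherwise, $\Aut^\circ(Q_0)$ is a non-zero abelian variety $A_1$, since it lifts to translations of $A_0$. By simplicity it acts transitively. The group scheme $\Aut^\circ(Q)$ becomes constant over a smallest finite extension $\bC(B')$, which is again $\Gamma$-stable. Over that field $Q$ is an $A_1$-torsor. It has finite order, and so maps onto $A_1$. Thus a cover of $X$ dominates $A_1\times B'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
We may assume that $X$ is smooth. Take the strict system $(c_i)$ of Lemma~\ref{lem:rank}. Let $X\ratmap B$ be the fibration defined by the field of invariant rational functions. A finite-index subgroup acts trivially on $B$. Identifying $\overline{\bC(B)}$ with $\bC$, we view the geometric generic fiber $V$ as a complex $\Gamma$-variety. It carries the whole system, by Lemma~\ref{lem:inherit}. Neither $V$ nor any of its covers or quotients has a non-constant invariant function.

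It follows that the Albanese map of every cover of $V$ is surjective with connected fibers. Indeed, a proper image would give a quotient of general type. A branch divisor would give a quotient abelian variety with an invariant ample divisor. In both cases $\Gamma$ would act on the quotient through a finite group.

In particular, the irregularities of the covers of $V$ are bounded. Choose a Galois cover $V'$, with group $F$, whose irregularity is maximal. Let $V'\to A$ be its Albanese map. We claim that every $c_i$ is trivial on the generic fiber of this map.

Suppose not. Among all covers $V_s$ of $V'$, choose one with a longest chain of fibrations
\[
V_s\longrightarrow V_{s-1}\longrightarrow\dots\longrightarrow V_0
\]
over $A$, where the dimensions strictly decrease and $V_0$ is a cover of $A$. By Lemma~\ref{lem:inherit}(3), the system has positive length on the generic fiber of some step $V_j\to V_{j-1}$. That fiber is simple, by Lemma~\ref{lem:simple} and the maximality of $s$. By Lemma~\ref{lem:irregular}, some cover of $V_j$ has irregularity greater than $q(V_{j-1})\ge\dim A$. Pulling it back to $V_s$ contradicts the choice of $V'$. This proves the claim.

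Consequently, all the $c_i$ descend along the fibration $V\ratmap A/F$. Hence $\dim A\ge g\ge n-3d$, and the dynamical rank of $G$ on $A/F$ is at least $r-2d$. The action on $A/F$ is induced by the affine action of $\Gamma$ on $A$.

Any two covers of maximal irregularity are dominated by a third, and the three Albanese varieties are isogenous. So the fibration $V\ratmap A/F$ does not depend on $V'$. It is therefore preserved by the Galois group of $\overline{\bC(B)}$ over $\bC(B)$, and descends to the required maps $X\ratmap Y\to B$.
\end{proof}

\begin{thebibliography}{BDPP13}

\bibitem[AX26]{AX26} M.~Abboud and J.~Xie, \emph{Dynamical degrees of twisted rational maps}, arXiv:2608.09275.

\bibitem[Ang96]{Ang96} F.~Angelini, \emph{An algebraic version of Demailly's asymptotic Morse inequalities}, Proc. Amer. Math. Soc. \textbf{124} (1996).

\bibitem[BGR17]{BGR17} J.~Bell, D.~Ghioca and Z.~Reichstein, \emph{On a dynamical version of a theorem of Rosenlicht}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{17} (2017).

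\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[CDY22]{CDY22} B.~Cadorel, Y.~Deng and K.~Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225.

\bibitem[Can99]{Can99} S.~Cantat, \emph{Dynamique des automorphismes des surfaces projectives complexes}, C. R. Acad. Sci. Paris \textbf{328} (1999).

\bibitem[DS04]{DS04} T.-C.~Dinh and N.~Sibony, \emph{Groupes commutatifs d'automorphismes d'une vari\'et\'e k\"ahl\'erienne compacte}, Duke Math. J. \textbf{123} (2004).

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

\bibitem[HL21]{HL21} F.~Hu and S.~Li, \emph{Free abelian group actions on normal projective varieties: sub-maximal dynamical rank case}, Canad. J. Math. \textbf{73} (2021).

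\bibitem[HK03]{HK03} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003).

\bibitem[JE26]{JE26} \emph{Jet estimates and canonical non-vanishing -- A survey}, arXiv:2612.21064.

\bibitem[K\"ur06]{Kur06} A.~K\"uronya, \emph{Asymptotic cohomological functions on projective varieties}, Amer. J. Math. \textbf{128} (2006).

\bibitem[LA26]{LA26} \emph{Log abundance via pluricanonical nonvanishing}, arXiv:2612.25116.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Leh15]{Leh15} B.~Lehmann, \emph{Numerical triviality and pseudo-effective divisors}, J. Pure Appl. Algebra \textbf{219} (2015).

\bibitem[Li26]{Li26} S.~Li, \emph{Free abelian group actions on projective fibered varieties}, arXiv:2610.25778.

\bibitem[Moc11]{Moc11} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque \textbf{340} (2011).

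\bibitem[NZ10]{NZ10} N.~Nakayama and D.-Q.~Zhang, \emph{Polarized endomorphisms of complex normal varieties}, Math. Ann. \textbf{346} (2010).

\bibitem[NN81]{NN81} M.~S.~Narasimhan and M.~V.~Nori, \emph{Polarisations on an abelian variety}, Proc. Indian Acad. Sci. Math. Sci. \textbf{90} (1981).

\bibitem[PZ03]{PZ03} A.~Pillay and M.~Ziegler, \emph{Jet spaces of varieties over differential and difference fields}, Selecta Math. \textbf{9} (2003).

\bibitem[Rei77]{Rei77} M.~Reid, \emph{Bogomolov's theorem $c_1^2\le4c_2$}, Proc. Int. Symp. on Algebraic Geometry (Kyoto, 1977).

\bibitem[Zha16]{Zha16} D.-Q.~Zhang, \emph{$n$-dimensional projective varieties with the action of an abelian group of rank $n-1$}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\end{thebibliography}

\end{document}
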